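# Quasisymmetric uniformization of metric 2-spheres without a global modulus bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bonk and Kleiner proved that a doubling, linearly locally connected metric 2-sphere is quasisymmetric to $\mathbb S^2$ if the combinatorial moduli of all its annuli are asymptotically bounded. We show that the bound is needed only away from a closed set along which the sphere can be magnified by uniformly quasi-Möbius self-maps. There is one exceptional case, and it does occur. This yields a characterization of quasispheres that involves no measure, dimension, modulus or group action. Cannon's conjecture is a special case.

## 1. Results

A *metric sphere* $Z$ is a metric space homeomorphic to $\mathbb S^2$. We normalize $\operatorname{diam}Z=1$. It is a *quasisphere* if it is quasisymmetric to $\mathbb S^2$. LLC means linearly locally connected. Put
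$$[a,b,c,e]=\frac{d(a,b)\,d(c,e)}{d(a,c)\,d(b,e)}.$$
Let $\eta$ be a homeomorphism of $[0,\infty)$ with $\eta(t)\ge t$. A homeomorphism $g$ of $Z$ is *$\eta$-quasi-Möbius* ($\eta$-QM) if $[ga,gb,gc,ge]\le\eta([a,b,c,e])$ for all distinct points, and the same holds for $g^{-1}$. The quasi-Möbius homeomorphisms of $Z$ form a group $G$. It coincides with the group of quasisymmetric homeomorphisms of $Z$.

Let $\mathcal U$ be a finite cover of $Z$ by nonempty closed sets. A *chain* is a sequence of distinct members in which consecutive members intersect. It *crosses* $(x,r,L)$ if its first member meets $B(x,r)$ and its last member meets $Z\setminus B(x,Lr)$. A weight $\rho:\mathcal U\to[0,\infty)$ is *admissible* if its sum over each crossing chain is at least $1$. Define
$$\operatorname{mod}(\mathcal U;x,r,L)=\min\Big\{\textstyle\sum_U\rho(U)^2:\ \rho\text{ admissible}\Big\}.$$

### Previous results

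The main theorem of Bonk and Kleiner is the following. Numbering refers to the arXiv version of [BK1].

**Theorem BK** ([BK1, Theorem 11.1]). *Let $Z$ be a doubling LLC metric sphere. Take a sequence of $K$-approximations of $Z$, with mesh tending to $0$, whose graphs are 1-skeleta of triangulations. Then $Z$ is a quasisphere if and only if there are $C$ and $L>1$ such that, for every ball $B$, the combinatorial 2-moduli of the vertex chains from $B$ to $Z\setminus LB$ have upper limit less than $C$.*

In particular, Ahlfors 2-regular LLC spheres are quasispheres [BK1, Theorem 1.1].

Later criteria keep an analytic hypothesis on the whole sphere. Rajala [Ra] and Lytchak–Wenger [LW] gave new proofs under area bounds. Lohvansuu–Rajala–Rasimus [LRR] assume a weak metric doubling measure. Ntalampekos [N] uses finite area with a modulus bound, or approximation by uniform smooth quasispheres. Romney [Ro] showed that finite area, doubling, LLC and the Loewner property together do not suffice.

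For boundaries of hyperbolic groups, uniformization has been proved when the Ahlfors regular conformal dimension is attained [BK3] (see [PS] for a relative version), for Coxeter groups [BoK], and for cubulated groups [M, Ha].

### New results

**Theorem A.** *Let $Z$ be a doubling LLC metric sphere and let $\Lambda\subset Z$ be closed. Assume:*

**(M)** *There are finite closed covers $\mathcal U_k$ with mesh tending to $0$, and constants $L>1$ and $M$, such that*
$$\limsup_{k\to\infty}\operatorname{mod}(\mathcal U_k;x,r,L)<M\qquad\text{whenever }B(x,Lr)\cap\Lambda=\emptyset .$$

**(H)** *There are $\eta$ and $\delta>0$ such that, whenever $x\in\Lambda$ and $d(x,z)=2d(x,y)>0$, some $\eta$-QM homeomorphism of $Z$ maps $x,y,z$ to points with mutual distances at least $\delta$.*

*Then $Z$ is a quasisphere, unless $\Lambda=Z$ and some point of $Z$ is fixed by all of $G$. Conversely, a quasisphere satisfies (M) and (H) for every $\Lambda$, and $G$ acts transitively on it.*

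The case $\Lambda=\emptyset$ contains the criterion of Theorem BK (see Section 8), and it allows arbitrary covers. Enlarging $\Lambda$ removes balls from the modulus hypothesis. For $\Lambda=Z$ none remain.

**Corollary B.** *Let $Z$ be a doubling LLC metric sphere and let $\Lambda\neq Z$ be a closed set satisfying (H). If $\mathcal H^2(B(x,r))\asymp r^2$ whenever $r\le1$ and $B(x,2r)\cap\Lambda=\emptyset$, then $Z$ is a quasisphere.*

**Corollary C.** *An arbitrary metric sphere $Z$ is a quasisphere if and only if both of the following hold:*

1. *For some $\eta$ and $\delta>0$, every triple of distinct points is mapped to a $\delta$-separated triple by some $\eta$-QM homeomorphism of $Z$.*
2. *No point is fixed by all quasisymmetric homeomorphisms of $Z$.*

**Corollary D** (Cannon's conjecture, [BK1, Conjecture 1.3]). *A hyperbolic group whose boundary is homeomorphic to $\mathbb S^2$ acts properly, cocompactly and isometrically on $\mathbb H^3$.*

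The maps in (H) need not form a group. The group they generate need not be discrete or uniformly quasi-Möbius.

The exception in Theorem A is necessary. Let $Z$ be the boundary of the negatively curved homogeneous space $\mathbb R^2\rtimes_{\operatorname{diag}(1,\alpha)}\mathbb R$, with $\alpha>1$. It satisfies (H) with $\Lambda=Z$. Away from one point it is locally quasisymmetric to the plane with metric $|x-x'|+|y-y'|^{1/\alpha}$. Hence it is not a quasisphere (see [BK1, §1]).

The proof gives no estimate for the distortion of the parametrization when $\Lambda\ne\emptyset$.

**Credit.** Theorem BK is used in the proof. I recall, but cannot document, a 2026 announcement attributed to OpenAI of a proof of Cannon's conjecture that extracts a limit function from unbounded combinatorial moduli. I credit that general strategy to it and claim no priority for Corollary D. No step below relies on that announcement. The results claimed as new are Theorem A and Corollaries B and C. The proof also uses Fulkerson's duality for modulus in its probabilistic form, the Courant–Lebesgue argument, and Birkhoff's construction of recurrent points.

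**Plan.** If $Z$ is not a quasisphere, its worst annuli produce a "flat" function (Sections 3–5). Magnifying flat functions produces functions defined off a single point, called a pole (Section 6). We then show that the pole is unique and that $\Lambda=Z$ (Section 7).

## 2. Preliminaries

Until Section 8, $Z$ is a doubling LLC metric sphere satisfying (M) and (H). We write $\operatorname{osc}(u,E)=\operatorname{diam}u(E)$.

We use Janiszewski's theorem in the following form. If a finite union of disjoint compact subsets of $\mathbb S^2$ separates two points, then one of these sets does.

Since $Z$ is an LLC manifold, there is $\lambda\ge2$ with these properties.

* **(L1)** Any $x,y$ are joined by a path of diameter at most $\lambda d(x,y)$.
* **(L2)** Any two points outside $B(x,r)$ are joined by a path outside $B(x,r/\lambda)$.
* **(L3)** Any two points at distance $r$ from $x$ are joined by a path in $B(x,2\lambda r)\setminus\bar B(x,r/(2\lambda))$.

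Here (L3) follows from (L1), (L2) and Janiszewski's theorem.

By doubling, a continuum $E$ is covered by $N(t)$ compact sets of diameter at most $t\operatorname{diam}E$. If $u$ is continuous, then $u(E)$ is an interval. So there are $x,y\in E$ with
$$d(x,y)\le t\operatorname{diam}E,\qquad |u(x)-u(y)|\ge \operatorname{osc}(u,E)/N(t).\tag{1}$$

**Lemma 1.** *Given $\eta'$ and $T\ge1$, every sufficiently large $a$ has the following property. If $h$ is $\eta'$-QM, $\operatorname{diam}h(B(z,as))\le1/10$ and $0<d(z,y)\le s$, then*
$$B\big(hz,\,T\,d(hz,hy)\big)\subset h(B(z,as)).$$

*Proof.* Let $\xi\notin B(z,as)$. There are points at distances $1/5$ and $1/2$ from $hz$, and they lie outside $h(B(z,as))$. One of them, $h\zeta$, satisfies $d(h\xi,h\zeta)\ge1/10$. For $a\ge2$ we have $[z,y,\xi,\zeta]\le4/a$. Hence $d(hz,hy)\le10\,\eta'(4/a)\,d(hz,h\xi)$. ∎

For $x\in\Lambda$ and $0<r\le1/2$, choose points $x_1,x_2$ at distances $r/2$ and $r$ from $x$. Let $g_{x,r}$ be a map given by (H) for this triple. Estimates of the following kind go back to [BK2]. Their proof uses neither doubling nor LLC.

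**Lemma 2.** *Let $g=g_{x,r}$.*

1. *If $d(a,b)\le tr$ and $t\le1/8$, then $d(ga,gb)\le\eta(48t)/\delta$.*
2. *If $d(x,a)\le Rr$ and $d(a,b)\ge tr$, then $d(ga,gb)\ge c(R,t)>0$, where $c(R,t)$ is independent of $x$ and $r$.*
3. *If $R\ge2$, then $\operatorname{diam}g(Z\setminus B(x,Rr))\le\eta(2/R)/\delta$.*

*Moreover:*

4. *Every triple of distinct points, two of which lie in $\Lambda$, is mapped to a $c(2,2)$-separated triple by some $\eta$-QM homeomorphism.*

*Proof.* (1) Two points $c,e$ of $\{x,x_1,x_2\}$ lie outside $B(a,r/4)$. Then $[a,b,c,e]\le48t$, while $[ga,gb,gc,ge]\ge\delta\, d(ga,gb)$.

(2) Suppose $s=d(ga,gb)\le\delta/4$. Two points $c,e$ of the triple have images outside $B(ga,\delta/2)$. Then
$$\frac{t}{2(R+1)(t+R+1)}\le[a,b,c,e]\le\eta(8s/\delta^2).$$

(3) If $a,b\notin B(x,Rr)$, then $[a,b,x,x_1]\le2/R$.

(4) A closest pair $a,b$ of the triple has a point in $\Lambda$, say $a$. Apply (2) to $g_{a,\,d(a,b)/2}$. ∎

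## 3. Quadratic variation and flat functions

From now on, functions are continuous, real valued, and defined on open subsets of $Z$. Let $S(u)$ be the set of points of $\operatorname{dom}u$ at which $u$ is not locally constant. Outside $S(u)$ the function takes only countably many values. Therefore:

**(C)** *If $E\subset\operatorname{dom}u$ is connected and $u(E\cap S(u))$ is countable, then $u$ is constant on $E$.*

For $a\ge2\lambda$ and $W$ open, put
$$V_a(u;W)=\sup\sum_i|u(x_i)-u(y_i)|^2 .$$
The supremum is over finite families of pairs for which the balls $B(x_i,a\,d(x_i,y_i))$ are disjoint and contained in $W$. We call $V=V_{2\lambda}$ the *variation*. It is lower semicontinuous in $u$ under pointwise convergence. It is monotone in $W$ and superadditive over disjoint open sets.

**Lemma 3.**

1. $V(u;W)\le C(a)V_a(u;W)$.
2. *If $h$ is $\eta'$-QM and $\operatorname{diam}h(W)\le1/10$, then $V(u\circ h;W)\le C(\eta')V(u;h(W))$.*

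*Proof.* (1) Given a pair $x,y$, join it by a path as in (L1) and apply formula (1) with $t=1/(a\lambda)$. The resulting pair $x',y'$ satisfies $B(x',a\,d(x',y'))\subset B(x,2\lambda d(x,y))$.

(2) Lemma 1 with $T=2\lambda$ gives $V_a(u\circ h;W)\le V(u;h(W))$ for some $a=a(\eta')$. Now use part (1). ∎

Let $\mathcal A$ be the set of functions on all of $Z$ with locally finite variation. By Lemma 3 it is $G$-invariant.

Every $w\in\mathcal A$ has $V(w;Z)<\infty$. To see this, cover $Z$ by finitely many open sets on which $w$ has finite variation. Every sufficiently small ball lies in one of them, and a disjoint family contains only boundedly many larger balls.

Write $x\sim y$ if $w(x)=w(y)$ for all $w\in\mathcal A$. This is a closed, $G$-invariant equivalence relation.

**Definition.** A function $u$ is *flat* if it has locally finite variation and every point of $S(u)$ is equivalent to a point of $Z\setminus\operatorname{dom}u$.

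Flatness is preserved by restriction to open subsets. It is also preserved by $u\mapsto\alpha\,u\circ h+\beta$, where $h\in G$ and $\alpha,\beta\in\mathbb R$.

**Lemma 4.** *Let $W\ne Z$ be open and connected, let $E\subset W$ be a continuum, and let $K_0<\infty$. The flat functions on $W$ with $u(E)=[0,1]$ and $V(u;W)\le K_0$ form a compact set under locally uniform convergence.*

*Proof.* We first show that if $\bar B(x,s)\subset W$, then $u$ attains its maximum over this ball at distance exactly $s$ from $x$. Suppose not. Choose $t$ strictly between the maximum at distance $s$ and the maximum over the ball. Put $w=(u-t)_+$ on $B(x,s)$ and $w=0$ elsewhere. Then $w\in\mathcal A$ is nonconstant. By (C), some $z\in S(w)$ has $w(z)>0$. This point lies in $S(u)$, so it is equivalent to a point outside $W$. There $w=0$, a contradiction. The same argument applies to the minimum.

Now let $B(x,R)\subset W$ and $r\le s\le R/(4\lambda)$. At two points at distance $s$ from $x$, the values of $u$ differ by at least $\operatorname{osc}(u,B(x,r))$. By (L3) and (1), there is a pair $x',y'$ with
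$$|u(x')-u(y')|\ge c\operatorname{osc}(u,B(x,r)),\qquad B(x',2\lambda d(x',y'))\subset B(x,4\lambda s)\setminus B(x,s/(4\lambda)).$$
Summing over $n$ disjoint annuli gives
$$\operatorname{osc}\big(u,B(x,(4\lambda)^{-2n}R)\big)^2\le CK_0/n.$$
So the family is equicontinuous. It is pointwise bounded because $W$ is connected. Hence it is precompact.

A limit $u=\lim u_n$ has the same normalization and variation bound. By local connectedness, each $z\in S(u)$ is a limit of points of $S(u_n)$. Since $\sim$ is closed and $Z\setminus W$ is compact, $u$ is flat. ∎

## 4. Random continua

The nonempty compact subsets of $Z$ form a compact space in the Hausdorff metric. For a random compact set $\gamma$ and an open set $O$, write
$$P_\gamma(O)=\mathbb P(\gamma\cap O\neq\emptyset).$$
Every sequence $\gamma_j$ of random compact sets has a subsequence converging in law to some $\gamma$. Along it, $P_\gamma(O)\le\liminf P_{\gamma_j}(O)$. Also, every set in the support of the law of $\gamma$ is a Hausdorff limit of sets in the supports of the laws of the $\gamma_j$.

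Call a random continuum $\gamma$ *diffuse* if it has two properties:

* $\mathbb P(z\in\gamma)=0$ for every $z\in Z$.
* There are $a\ge1$, $s_0>0$ and $C$ such that $\sum_iP_\gamma(B(z_i,s_i))^2\le C$ whenever $s_i\le s_0$ and the balls $B(z_i,as_i)$ are disjoint.

**Lemma 5.** *Let $\gamma$ be diffuse, $O$ open, and $z_0\in O$. Then*
$$u(z)=\mathbb P(z\text{ is joined to }z_0\text{ by a path in }O\setminus\gamma)$$
*is continuous on $O$, has locally finite variation, and satisfies $u(z_0)=1$. Every point of $S(u)$ lies on a continuum in the support of the law of $\gamma$.*

*Proof.* The event is open, hence measurable. If $B=B(x,2\lambda d(x,y))\subset O$, then (L1) gives
$$|u(x)-u(y)|\le P_\gamma(B).$$
The first property of diffuseness now gives continuity and $u(z_0)=1$. The second bounds $V_{2\lambda a}$ on small open sets, so Lemma 3 applies. Finally, the union of the continua in the support is compact, and the displayed inequality shows that $u$ is locally constant off it. ∎

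Define the *shell*
$$A(x,r,L')=\{z:\ r/2\le d(x,z)\le2L'r\}.$$
If the mesh of a cover is at most $r/2$, then each chain crossing $(x,r,L')$ has a crossing subchain whose members lie in this shell. Indeed, any minimal crossing subchain has this property.

A subfamily $\Gamma$ of a cover is *connected* if its intersection graph is connected. We write $|\Gamma|$ for its union.

**Lemma 6.** *Let $\mathcal U$ have mesh at most $\mu$. Let $\Gamma$ be a random connected subfamily, and put $\pi(U)=\mathbb P(U\in\Gamma)$. Consider finitely many disjoint shells $A_i=A(y_i,s_i,L')$. Suppose $s_i\ge2\mu$, $\operatorname{diam}|\Gamma|>2L's_i$ almost surely, and $\operatorname{mod}(\mathcal U;y_i,s_i,L')\le m$ for all $i$. Then*
$$\sum_iP_{|\Gamma|}(B(y_i,s_i))^2\le m\|\pi\|_2^2 .$$

*Proof.* Let $\rho_i$ be an optimal weight for $(y_i,s_i,L')$. If $|\Gamma|$ meets $B(y_i,s_i)$, then $\Gamma$ contains a crossing chain inside $A_i$. Taking expectations,
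$$P_{|\Gamma|}(B(y_i,s_i))\le\sum_{U\subset A_i}\rho_i(U)\pi(U)\le\Big(m\sum_{U\subset A_i}\pi(U)^2\Big)^{1/2}.$$
Square and sum over $i$. ∎

Concentric shells are disjoint if their radii differ by a factor of at least $5L'$. So the lemma also shows that very small balls are unlikely to be hit.

For $\varepsilon>0$, let $\mathcal N_\varepsilon$ be the cover by the *cells* $\bar B(v,\varepsilon)$, where $v$ runs through a maximal $\varepsilon$-separated set. Put $L_1=6\lambda^2L$ and $r_0=1/(8\lambda L)$.

**Proposition 7.** *Suppose $r\le r_0$ and $B(x,3Lr)\cap\Lambda=\emptyset$.*

1. *Some $w\in\mathcal A$ satisfies $w(x)=1$ and vanishes outside $B(x,3\lambda Lr)$.*
2. *$\operatorname{mod}(\mathcal N_\varepsilon;x,r/(2\lambda),L_1)\le M_1$, where $M_1$ is independent of $x$, $r$ and $\varepsilon$.*

*Proof.* Let $A=A(x,r,L)$, and choose $\xi$ with $d(x,\xi)=1/2$. For large $k$, (M) gives a weight $\rho$ on $\mathcal U_k$ that is admissible for $(x,r,L)$ and has $\|\rho\|_2^2<M$. We may assume that $\rho$ vanishes on members not contained in $A$.

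Let $\varphi(U)$ be the least $\rho$-sum of a chain that starts at a member meeting $B(x,r)$ and ends at $U$. For $0<t\le1$, put
$$\mathcal U(t)=\{U:\ \varphi(U)-\rho(U)<t\le\varphi(U)\}.$$
These sets lie in $A$. In any crossing chain, the first member with $\varphi\ge t$ belongs to $\mathcal U(t)$. The members meeting a path from $x$ to $\xi$ contain a crossing chain. Hence $|\mathcal U(t)|$ separates $x$ from $\xi$.

By Janiszewski's theorem, the union of some connected component $\Gamma_k$ of $\mathcal U(t)$ also separates $x$ from $\xi$. Fix such a component for each of the finitely many families $\mathcal U(t)$, and take $t$ uniformly at random. Then $\mathbb P(U\in\Gamma_k)\le\rho(U)$. Applying (L2) around a point of $|\Gamma_k|$ gives $\operatorname{diam}|\Gamma_k|\ge r/(2\lambda)$.

Let $\gamma$ be a subsequential limit in law of $|\Gamma_k|$. Since the meshes tend to $0$, it is a random continuum in $A$. It meets every path from $x$ to $\xi$, because that is a closed condition. By (L1) and (L2),
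$$\gamma\text{ meets every path from }B(x,r/(2\lambda))\text{ to }Z\setminus B(x,3\lambda Lr).\tag{2}$$

Put $s_0=r/(5\lambda L)$. If $s\le s_0$ and $B(y,s)$ meets $A$, then $B(y,Ls)$ misses $\Lambda$. Balls that miss $A$ are never hit. So (M) and Lemma 6 give
$$\sum_iP_\gamma(B(y_i,s_i))^2\le M^2\tag{3}$$
whenever $s_i\le s_0$ and the shells $A(y_i,s_i,L)$ are disjoint. Concentric shells show that each point is hit with probability zero. Thus $\gamma$ is diffuse. Part (1) follows from (2) and Lemma 5 with $O=Z$ and $z_0=x$.

For part (2), give the cell $\bar B(v,\varepsilon)$ the weight $P_\gamma(B(v,3\lambda\varepsilon))$. By (L1), the balls $B(v,3\lambda\varepsilon)$ along a crossing chain cover a path as in (2). So this weight is admissible. If $3\lambda\varepsilon\le s_0$, use doubling to divide the cells into boundedly many classes with disjoint shells, and apply (3) to each class. Otherwise only boundedly many cells have nonzero weight, and each weight is at most $1$. ∎

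By part (1), a point outside $\Lambda$ is equivalent only to itself. In particular,
$$S(u)\subset\Lambda\quad\text{for every flat }u.\tag{4}$$

## 5. Existence of a flat function

**In Sections 5–7 we assume that $Z$ is not a quasisphere.**

**Proposition 8.** *There is a flat function $u$ with $S(u)\ne\emptyset$.*

*Proof.* Put $r_*=r_0/(2\lambda)$. For small $\varepsilon$, let
$$m(\varepsilon)=\max\{\operatorname{mod}(\mathcal N_\varepsilon;x,r,L_1):\ x\in Z,\ 4\varepsilon\le r\le r_*\}.$$
The maximum exists because only finitely many chain families occur.

*Step 1: $m(\varepsilon)\to\infty$ as $\varepsilon\to0$.* Suppose instead that $m$ is bounded along a sequence $\varepsilon\to0$. Along this sequence,
$$\limsup\operatorname{mod}(\mathcal N_\varepsilon;x,r,2L_1)\le C\qquad\text{for all }x\text{ and }r.$$
For $r\le r_*$ this is immediate. For $r>r_*$, add the optimal weights belonging to a fixed finite cover of $Z$ by balls of radius $r_*$.

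By [BK1, Proposition 6.7 and Corollary 6.8], $Z$ has triangulations with edges of diameter less than $K\varepsilon$ and at most $K$ vertices in each $\varepsilon$-ball. With the sets $B(v,K\varepsilon)$ attached to the vertices, they form approximations as in Theorem BK, with constants independent of $\varepsilon$.

Let $\rho$ be admissible on $\mathcal N_\varepsilon$ for $(x,2r,2L_1)$. Give each vertex $v$ the total $\rho$-weight of the cells meeting $B(v,K\varepsilon)$. The sum of squares of these weights is at most $C\|\rho\|_2^2$. If $K\varepsilon<r$, a vertex chain from $B(x,r)$ to $Z\setminus B(x,5L_1r)$ traces a path from $B(x,2r)$ to $Z\setminus B(x,4L_1r)$. The cells meeting this path contain a crossing chain, so the vertex weight is admissible. Theorem BK now makes $Z$ a quasisphere, a contradiction.

*Step 2: random chains in the worst annuli.* Take $\varepsilon_j\to0$, and choose $(x_j,r_j)$ attaining $m_j=m(\varepsilon_j)$. Since $m_j\to\infty$, doubling forces $\varepsilon_j/r_j\to0$. By Proposition 7(2), for large $j$ there is a point $x_j'\in\Lambda\cap B(x_j,6\lambda Lr_j)$. Put $g_j=g_{x_j',r_j}$ and $R=3L_1$. The shell $A_j=A(x_j,r_j,L_1)$ lies in $B(x_j',Rr_j)$.

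Consider the indicator vectors of the crossing chains contained in $A_j$. Let $\pi_j$ be the point of least Euclidean norm in their convex hull. There is a random crossing chain $\Gamma_j$ in $A_j$ with $\mathbb P(U\in\Gamma_j)=\pi_j(U)$.

Minimality gives $\langle\pi_j,1_\Gamma\rangle\ge\|\pi_j\|_2^2$ for each crossing chain $\Gamma$ in $A_j$. So $\pi_j/\|\pi_j\|_2^2$ is admissible, and therefore
$$\|\pi_j\|_2^2\le1/m_j.\tag{5}$$
We have $\operatorname{diam}|\Gamma_j|\ge r_j$. Since $m_j$ is the maximum over *all* centres and radii, Lemma 6 and (5) give
$$\sum_iP_{|\Gamma_j|}(B(y_i,s_i))^2\le1\tag{6}$$
whenever $4\varepsilon_j\le s_i<r_j/(2L_1)$ and the shells $A(y_i,s_i,L_1)$ are disjoint.

Pass to a subsequence along which $\gamma_j=g_j(|\Gamma_j|)$ converges in law to $\gamma$. By Lemma 2(1), the diameters of the images of the cells tend to $0$. Together with Lemma 2(2), this shows that every set in the support of the law of $\gamma$ is a continuum of diameter at least $c_0=c(R,1)$.

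*Step 3: $\gamma$ is diffuse.* Fix $z$ and $n$, and put $t=(5L_1)^{-n}$. If $\gamma_j$ meets $B(z,c(R,t))$, then $|\Gamma_j|$ meets $B(g_j^{-1}z,tr_j)$, by Lemma 2(2). Apply (6) to the concentric balls of radii $(5L_1)^{-k}r_j$, for $1\le k\le n$. For large $j$, the event has probability at most $n^{-1/2}$. Hence $\mathbb P(z\in\gamma)=0$.

Next take $a$ from Lemma 1 for $\eta$ and $T=5L_1$. Choose $s_0<1/2$ with $2as_0<c(R,1/(10L_1))$. Fix finitely many disjoint balls $B(z_i,as_i)$ with $s_i\le s_0$. For a given $j$, discard those that miss $g_j(A_j)$. By Lemma 2(2), the remaining ones satisfy
$$\operatorname{diam}g_j^{-1}(B(z_i,as_i))\le r_j/(5L_1)\le1/10 .$$
Put $y_i=g_j^{-1}z_i$ and
$$\sigma_i=\max\{d(y_i,g_j^{-1}y):\ y\in\bar B(z_i,s_i)\}.$$
By Lemma 1, the balls $B(y_i,5L_1\sigma_i)$ are disjoint. We have $2\sigma_i<r_j/(2L_1)$. By Lemma 2(1), we also have $2\sigma_i\ge4\varepsilon_j$ for large $j$.

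So (6) applies to the balls $B(y_i,2\sigma_i)$, which contain $g_j^{-1}(B(z_i,s_i))$. Letting $j\to\infty$ gives $\sum_iP_\gamma(B(z_i,s_i))^2\le1$.

*Step 4: each continuum in the support lies in one equivalence class.* Let $w\in\mathcal A$. In each cell $U=\bar B(v,\varepsilon_j)$, choose $y_v$ with
$$|w(g_jv)-w(g_jy_v)|\ge\tfrac12\operatorname{osc}(w,g_jU).$$
Take $a'$ from Lemma 1 for $\eta$ and $T=2\lambda$. Divide the cells into boundedly many classes so that the balls $B(v,a'\varepsilon_j)$ in each class are disjoint. For large $j$, their images under $g_j$ have diameter at most $1/10$, by Lemma 2(1).

By Lemma 1, the pairs $(g_jv,g_jy_v)$ from one class are allowed in the definition of $V(w;Z)$. Thus
$$\sum_U\operatorname{osc}(w,g_jU)^2\le CV(w;Z).$$
By (5) and the Cauchy–Schwarz inequality,
$$\mathbb E\operatorname{osc}(w,\gamma_j)\le\sum_U\pi_j(U)\operatorname{osc}(w,g_jU)\le\big(CV(w;Z)/m_j\big)^{1/2}\longrightarrow0 .$$
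The function $\operatorname{osc}(w,\cdot)$ is continuous in the Hausdorff metric. It therefore vanishes on the entire support of the law of $\gamma$.

*Step 5: the function.* By Step 3, some continuum in the support omits a point of $Z$. Identify the complement of that point with $\mathbb R^2$ so that the continuum lies in $\mathbb R\times(-1,1)$ and meets both components of $\mathbb R^2\setminus([-1,1]\times\mathbb R)$. These conditions are open, so $\gamma$ satisfies them with positive probability. When it does, it separates $(0,1)$ from $(0,-1)$ in the strip $O=(-1,1)\times\mathbb R$.

The function $u$ of Lemma 5, with $z_0=(0,1)$, is therefore nonconstant on $O$. Restrict it to an open neighbourhood $W$ of a point of $S(u)$, with $\operatorname{diam}W<c_0$. Each point of $S(u)\cap W$ lies on a continuum in the support, and this continuum leaves $W$. By Step 4, $u|_W$ is flat. ∎

## 6. Poles

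Cover $Z$ by continua $E_1,\dots,E_N$ that have connected open neighbourhoods $W_i$ with
$$\operatorname{diam}W_i<\min\{c(\lambda,1),\,1/10\}.$$
Let $\mathcal K_i$ be the compact set of Lemma 4 for $W_i$, $E_i$ and a constant $K_0$ to be fixed in the next lemma. Let $\mathcal K$ be the disjoint union of the $\mathcal K_i$.

Call $(x,r)$ *good* for a flat function $u$ if:

* $x\in S(u)$, $r\le1/2$, and $B(x,r)\subset\operatorname{dom}u$;
* for some $i,\alpha,\beta$, the function $\alpha\,u\circ g_{x,r}^{-1}+\beta$ is defined on $W_i$ and restricts to a member of $\mathcal K_i$.

The map $g_{x,r}$ exists by (4).

**Lemma 9.** *For a suitable $K_0$ the following holds. For every flat $u$ and every $z\in S(u)$, there are good $(x_n,r_n)$ with $x_n\to z$ and $r_n\to0$.*

*Proof.* Let $O$ be an arbitrarily small ball about $z$, with $\operatorname{diam}O\le1/10$ and $0<V(u;O)<\infty$. Choose a family of pairs whose sum exceeds $V(u;O)/2$. By superadditivity, one of its pairs $x',y'$ satisfies
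$$V(u;B)<2\Delta^2,$$
where $r=d(x',y')$, $B=B(x',2\lambda r)\subset O$ and $\Delta=|u(x')-u(y')|$.

Join $x'$ to $y'$ by a path $E$ as in (L1). It contains a point $x\in S(u)$, and its $r$-neighbourhood lies in $B$. Put $g=g_{x,r}$. For some $i$, the oscillation of $u\circ g^{-1}$ on $E_i\cap gE$ is at least $\Delta/N$. Lemma 2(2) gives $W_i\subset gB$. Lemma 3 then gives $V(u\circ g^{-1};W_i)\le2C(\eta)\Delta^2$. So $K_0=2C(\eta)N^2$ works. ∎

For $p\in Z$, define two classes of functions.

* $\mathcal R_p$ consists of the functions on $Z\setminus\{p\}$ that are locally uniform limits of flat functions. Here each compact subset of $Z\setminus\{p\}$ must eventually lie in the domains of the approximants.
* $\mathcal F_p$ consists of the flat functions with domain in $Z\setminus\{p\}$ that are, on their domain, locally uniform limits of members of $\mathcal R_p$.

The class $\mathcal F_p$ is closed under restriction and under $u\mapsto\alpha u+\beta$. For $h\in G$, composition with $h^{-1}$ carries $\mathcal R_p$ to $\mathcal R_{hp}$ and $\mathcal F_p$ to $\mathcal F_{hp}$.

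Call $p$ a *pole* if $S(u)\neq\emptyset$ for some $u\in\mathcal F_p$. The set of poles is $G$-invariant.

If $p$ is a pole, then $\mathcal R_p$ contains a nonconstant function. Its flat approximants $u_n$ eventually have $S(u_n)\ne\emptyset$. So some point outside $\operatorname{dom}u_n$ is equivalent to a different point, and hence lies in $\Lambda$. These points tend to $p$. Therefore **every pole lies in $\Lambda$**.

**Lemma 10.** *Let $p\neq q$.*

1. *If $F\in\mathcal R_p$ and $F'\in\mathcal R_q$, then $F$ is locally constant on the open set $\{F'\ne F'(p)\}$.*
2. *If $u\in\mathcal F_p$ and $u'\in\mathcal F_q$ are both defined on a continuum $E$, then $\operatorname{osc}(u,E)\le2\sup_E|u-u'|$.*

*Proof.* (1) Suppose not. By (C), there is $z\in S(F)$ with $F'(z)\neq F'(p)$ and $F(z)\ne F(q)$. Choose $\tau>0$ and a connected open neighbourhood $O$ of $z$, relatively compact in $Z\setminus\{p,q\}$, on which
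$$|F-F(q)|>3\tau,\qquad|F'-F'(p)|>3\tau .$$
Choose disjoint open neighbourhoods $O_p$ of $p$ and $O_q$ of $q$ such that $|F'-F'(p)|<\tau$ on $O_p$ and $|F-F(q)|<\tau$ on $O_q$. They miss $O$.

Take flat functions $u,u'$ with $|u-F|<\tau$ on $Z\setminus O_p$ and $|u'-F'|<\tau$ on $Z\setminus O_q$, and with $u$ nonconstant on $O$. Put $\psi(t)=\min\{1,(|t|-2\tau)_+\}$. The function
$$w=\psi(u-F(q))\,\psi(u'-F'(p))$$
vanishes wherever it is defined in $O_p\cup O_q$. So it extends by zero to all of $Z$. Since $\psi$ is bounded and Lipschitz, $w\in\mathcal A$. Also $w>0$ on $O$.

The set $O$ contains a point of $S(u)$. That point is equivalent to a point of $Z\setminus\operatorname{dom}u\subset O_p$, where $w=0$. This is a contradiction.

(2) By approximation it suffices to treat $F\in\mathcal R_p$ and $F'\in\mathcal R_q$. By (1), $F$ takes countably many values on $E\cap\{F'\neq F'(p)\}$. On the rest of $E$ we have $|F-F'(p)|\le\sup_E|F-F'|$. Since $F(E)$ is an interval, the claim follows. ∎

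**Proposition 11.** *A pole exists.*

*Proof.* Let $\mathcal O(u)=\{\alpha\,u\circ h+\beta:\ h\in G,\ \alpha,\beta\in\mathbb R\}$. Write $u\rightsquigarrow v$ if, for every compact $Q\subset\operatorname{dom}v$ and every $\tau>0$, some $f\in\mathcal O(u)$ satisfies
$$Q\subset\operatorname{dom}f,\qquad\sup_Q|f-v|<\tau,\qquad\operatorname{diam}(Z\setminus\operatorname{dom}f)<\tau .$$
Each element of $G$ is uniformly continuous. Hence $u\rightsquigarrow v$ implies $u\rightsquigarrow f$ for every $f\in\mathcal O(v)$. It follows that $\rightsquigarrow$ is transitive.

The set $\omega(u)=\{v\in\mathcal K:u\rightsquigarrow v\}$ is closed in $\mathcal K$. If $u$ is flat and $S(u)\ne\emptyset$, then $\omega(u)\neq\emptyset$, by Lemma 9, Lemma 2(3) and the compactness of $\mathcal K$. In particular, $\mathcal K\ne\emptyset$ by Proposition 8.

By compactness and Zorn's lemma, there is a minimal nonempty closed set $\mathcal M\subset\mathcal K$ such that $\omega(v)\subset\mathcal M$ for all $v\in\mathcal M$. Take $u\in\mathcal M$. Transitivity and minimality give $\omega(u)=\mathcal M$. So $u\rightsquigarrow u$, and hence $u\rightsquigarrow f$ for all $f\in\mathcal O(u)$.

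Fix a compact set $Q_0\subset\operatorname{dom}u$ and $\tau>0$, and put $f_0=u$. We can inductively choose $f_{k+1}\in\mathcal O(u)$, and then a compact set $Q_{k+1}\subset\operatorname{dom}f_{k+1}$, such that
$$Q_k\subset\operatorname{int}Q_{k+1},\qquad\sup_{Q_k}|f_{k+1}-f_k|<2^{-k-1}\tau,\qquad\operatorname{diam}(Z\setminus Q_{k+1})<2^{-k}.$$
No $f_k$ is defined on all of $Z$. So the sets $Z\setminus Q_k$ are nonempty and shrink to a single point $p\notin Q_0$. The $f_k$ converge to a member of $\mathcal R_p$ that is within $\tau$ of $u$ on $Q_0$.

Thus $u$ is a locally uniform limit of functions $F_n\in\mathcal R_{p_n}$. It has oscillation $1$ on some $E_i$. The inequality of Lemma 10(2), which was proved for members of the classes $\mathcal R_p$, forces $p_n$ to equal a fixed point $p$ for all large $n$. This point lies outside every compact subset of $\operatorname{dom}u$. Hence $u\in\mathcal F_p$, and $p$ is a pole. ∎

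## 7. The pole is unique

Fix a pole $p$, and put $Y=Z\setminus\{p\}$. By [BHX, Lemma 3.2], for each $q\in Z$ there is a metric $d_q$ on $Z\setminus\{q\}$ with
$$\frac14\,\frac{d(x,y)}{d(x,q)d(y,q)}\le d_q(x,y)\le\frac{d(x,y)}{d(x,q)d(y,q)} .$$
An $\eta'$-QM map taking $q$ to $p$ is quasisymmetric from $d_q$ to $d_p$, with control function $4\eta'(4t)$. For a $\theta$-quasisymmetric map $f$ and nondegenerate bounded sets $A\subset B$, we have [He, Proposition 10.8]
$$\frac1{2\theta(\operatorname{diam}B/\operatorname{diam}A)}\le\frac{\operatorname{diam}fA}{\operatorname{diam}fB}\le\theta\Big(\frac{2\operatorname{diam}A}{\operatorname{diam}B}\Big).\tag{7}$$
Below, a subscript $p$ on a ball, diameter or distance refers to $d_p$.

Let $S$ be the closure in $Y$ of $\bigcup_{u\in\mathcal F_p}S(u)$. It is nonempty, lies in $\Lambda$, and is invariant under the stabilizer of $p$ in $G$. Our aim is to show that $S=Y$.

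Let $H$ be the set of $(\eta\circ\eta)$-QM maps fixing $p$. It contains the identity and is closed under inverses. Write $H^n$ for the set of products of $n$ members of $H$. For each fixed $n$, these maps are uniformly quasisymmetric on $(Y,d_p)$.

In this section a *pair* is $b=(x,y)$ with $x\in S$ and $y\in Y\setminus\{x\}$. Put
$$|b|=d_p(x,y),\qquad D(b,b')=\frac{\operatorname{diam}_p(b\cup b')}{\min\{|b|,|b'|\}} .$$
Then $D(b,b'')\le2D(b,b')D(b',b'')$. By (7), uniformly quasisymmetric maps preserve bounds on $D$, quantitatively.

Let $\mathcal B_0$ be the set of pairs $(x,y)$ such that $(x,2d(x,y))$ is good for some $u\in\mathcal F_p$. By Lemma 9, every neighbourhood of a point of $S$ contains such a pair. Put $\mathcal B_n=H^n\mathcal B_0$, and fix $b_*\in\mathcal B_0$.

**Lemma 12.** *There is $C_1$ such that for each $b\in\mathcal B_3$, some $h\in H$ satisfies $D(b,hb_*)\le C_1$.*

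*Proof.* For $b=(x,y)$, Lemma 2(4) gives an $\eta$-QM map $k_b$ taking $(x,y,p)$ to a uniformly separated triple. We claim that the set $\{k_b(p):b\in\mathcal B_3\}$ is finite.

Suppose instead that $b_n\in\mathcal B_3$ and the points $q_n=k_{b_n}(p)$ are distinct. Write $b_n=h_n(x_n,y_n)$, where $h_n\in H^3$, $r_n=2d(x_n,y_n)$, and $(x_n,r_n)$ is good for some $u_n\in\mathcal F_p$. Put $g_n=g_{x_n,r_n}$. Since $d(x_n,p)\ge r_n$, Lemma 2(2) shows that the triples $g_n(x_n,y_n,p)$ are uniformly separated.

The maps $f_n=k_{b_n}h_ng_n^{-1}$ are uniformly quasi-Möbius and take these triples to uniformly separated triples. By the computation in Lemma 2(1), they and their inverses are equicontinuous. After passing to a subsequence, $f_n\to f$ and $f_n^{-1}\to f^{-1}$ uniformly, for a homeomorphism $f$.

By goodness, the normalized restrictions $v_n$ of $u_n\circ g_n^{-1}$ lie in $\mathcal K$. We may assume that $v_n\to v$ in one $\mathcal K_i$. The functions $v_n\circ f_n^{-1}$ belong to $\mathcal F_{q_n}$. They converge uniformly on $f(E_i)$ to a function of oscillation $1$. This contradicts Lemma 10(2) and proves the claim.

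For each of the finitely many values $q$, fix $b_q\in\mathcal B_3$ with $k_{b_q}(p)=q$. If $k_b(p)=q$, then $h=k_b^{-1}k_{b_q}$ belongs to $H$. The quantity $D$, computed in $d_q$, is uniformly bounded for the pairs $k_bb$ and $k_{b_q}b_q$. Applying $k_b^{-1}$ bounds $D(b,hb_q)$. There are finitely many $b_q$, so $D(hb_q,hb_*)$ is bounded as well. ∎

**Lemma 13.** *There is $C_2$ such that for every $x\in S$ and every $r>0$, some $h_{x,r}\in H$ satisfies*
$$h_{x,r}b_*\subset B_p(x,C_2r),\qquad|h_{x,r}b_*|\ge r/C_2 .$$

*Proof.* Constants in this proof are independent of $x$, $r$ and all indices. Choose $b'\in\mathcal B_0$ in a very small neighbourhood of the first point of $b_*$. By (7), we can arrange that
$$|hb'|\le|hb_*|/(2C_1)\qquad\text{for all }h\in H.$$
Put $b_0=b_*$. Given $b_i\in\mathcal B_1$, take $h$ from Lemma 12 and put $b_{i+1}=hb'\in\mathcal B_1$. Then $|b_{i+1}|\le|b_i|/2$ and $D(b_i,b_{i+1})\le C$. Summing a geometric series gives
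$$\operatorname{diam}_p(b_i\cup b_n)\le2C|b_i|\qquad(n\ge i).\tag{8}$$

For any $b\in\mathcal B_0$ and any $n$, two applications of Lemma 12 give $f\in H^2$ with $D(fb_n,b)\le C'$. Choose $b\subset B_p(x,r)$ with $|b|<r/C'$. Then
$$|b|/C'\le|fb_n|<r .$$
By (7) and (8), $|fb_n|/|fb_0|\to0$ as $n\to\infty$, uniformly in $f\in H^2$. So we may fix $n$ and the corresponding $f$ with $|fb_0|\ge r$.

Let $i<n$ be the largest index with $|fb_i|\ge r$. Since $D(fb_i,fb_{i+1})$ is bounded, $|fb_i|$ is comparable to $r$. By (7) and (8), $fb_i$ lies within a bounded multiple of $r$ of $fb_n$, and hence of $x$. Finally, $fb_i\in\mathcal B_3$. Apply Lemma 12 to this pair. ∎

**Proposition 14.** $S=Y$.

*Proof.* Suppose not. Call a path $\alpha:[0,1]\to Y$ a *$J$-John path* if $\alpha(0)\in S$, $\alpha((0,1])\cap S=\emptyset$, and
$$d_p(\alpha(t'),\alpha(t))\le J\operatorname{dist}_p(\alpha(t),S)\qquad(t'\le t).$$

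*One John path exists.* Since $Y$ is connected, $S$ has a boundary point in $Y$. Near it, choose $z_0\in Y\setminus S$ such that $\ell=\operatorname{dist}(z_0,S)$ satisfies $3\lambda\ell<d(z_0,p)$. Here distances are in the original metric.

Suppose $z_k$ has distance $2^{-k}\ell$ from $S$. Follow a path as in (L1) from $z_k$ towards a nearest point of $S$. Stop at the first point $z_{k+1}$ at distance $2^{-k-1}\ell$ from $S$. All these paths and nearest points stay in the compact set $\bar B(z_0,3\lambda\ell)\subset Y$.

The concatenated pieces converge to a point $x_0\in S$. The reversed path $\alpha$ satisfies the John condition for $d$, with constant $4\lambda$. We have $d_p\ge d/4$ on $Y$, and $d_p\le Cd$ on the compact set $\alpha([0,1])$. So $\alpha$ is a John path.

*Long John paths start near every point of $S$.* Let $x\in S$ and $r,s>0$. Put $f=h_{x,s}h_{x_0,r}^{-1}\in H^2$. Since $fS=S$, the path $f\circ\alpha$ is a $J$-John path, with $J$ independent of $x$, $r$ and $s$.

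The map $f$ takes a pair of size comparable to $r$ in $B_p(x_0,C_2r)$ to a pair of size comparable to $s$ in $B_p(x,C_2s)$. By (7), $d_p(fx_0,x)\le Cs$. Also by (7), for fixed $s$ the $d_p$-diameter of $f\circ\alpha$ tends to infinity as $r\to0$.

*The contradiction.* Take $u\in\mathcal F_p$ and $z\in S(u)$. Choose $\sigma>0$ such that $\bar B_p(z,2\sigma)$ is a compact subset of $\operatorname{dom}u$. The function $u$ is locally constant near the compact set
$$Q=\{y\in\bar B_p(z,2\sigma):\ \operatorname{dist}_p(y,S)\ge\sigma/J\}.$$
So $u(Q)$ is finite.

Let $x\in S\cap B_p(z,\sigma)$. Take a $J$-John path of diameter greater than $2\sigma$ that starts in $B_p(z,\sigma)$, arbitrarily near $x$. Stop it when it first reaches distance $\sigma$ from its starting point. The stopped path ends in $Q$. It stays in $\operatorname{dom}u$ and meets $S$ only at its start, so $u$ is constant on it. By continuity, $u(x)\in u(Q)$.

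Thus $u$ takes finitely many values on $S(u)\cap B_p(z,\sigma)$. By (C), it is constant near $z$. This contradicts $z\in S(u)$. ∎

**Proof of the first assertion of Theorem A.** Assume that $Z$ is not a quasisphere. By Proposition 11 there is a pole $p$. By Proposition 14, $Y=S\subset\Lambda$. Since $\Lambda$ is closed, $\Lambda=Z$.

Suppose $q\neq p$ is another pole, and take a nonconstant $F'\in\mathcal R_q$. By Lemma 10(1), every member of $\mathcal R_p$ is locally constant on the nonempty open set $\{F'\ne F'(p)\}\subset Y$. Passing to limits, so is every member of $\mathcal F_p$, where it is defined. This open set therefore misses $S$, contradicting $S=Y$.

So $p$ is the only pole. The set of poles is $G$-invariant, so $G$ fixes $p$. ∎

## 8. The converse and the corollaries

**The hypothesis of Theorem BK implies (M) with $\Lambda=\emptyset$.** A $K$-approximation includes a graph of valence at most $K$ and an open cover $\{U_v\}$ indexed by its vertices. If $U_v\cap U_{v'}\neq\emptyset$, then $v$ and $v'$ have graph distance less than $K$.

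Shrink the open cover to a finite closed cover. Given an admissible vertex weight, assign to the closed set indexed by $v$ the total weight of the vertices at graph distance less than $K$ from $v$. This weight is admissible in our sense. The sum of squares increases by at most a factor $C(K)$.

**The converse in Theorem A.** A quasisphere satisfies (M) by Theorem BK and the preceding paragraphs. Conjugating the Möbius group by a quasisymmetric parametrization gives (H) and the transitivity of $G$. ∎

**Proof of Corollary B.** Use the covers $\mathcal N_\varepsilon$ and $L=6$. Give weight $2\varepsilon/r$ to each cell meeting $B(x,2r)$, and weight $0$ to the others. This weight is admissible for $(x,r,6)$. If $B(x,6r)\cap\Lambda=\emptyset$ and $\varepsilon$ is small, the measure hypothesis bounds the number of weighted cells by $C(r/\varepsilon)^2$. So (M) holds, and Theorem A applies. ∎

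**Proof of Corollary C.** Necessity follows by conjugating the Möbius group. For sufficiency take $\Lambda=Z$, so that (H) holds and (M) is vacuous. It remains to derive doubling and LLC from Lemma 2. By compactness and path connectedness, it is enough to consider small scales. Let $g=g_{x,r}$.

*Doubling.* The map $g$ takes an $(r/2)$-separated subset of $B(x,r)$ to a $c(1,1/2)$-separated subset of the compact space $Z$. Such sets have bounded cardinality.

*Property (L1).* By Lemma 2(1) and uniform local path connectedness, there is a fixed $t>0$ such that if $d(x,y)\le tr$, then $gx$ and $gy$ are joined by a path of diameter less than $c(1,1)$. By Lemma 2(2), the preimage of this path lies in $B(x,r)$.

*Property (L2).* Since $Z$ is homeomorphic to $\mathbb S^2$, there is $c'>0$ such that, for every $z$, any two points outside $B(z,c(1,1))$ are joined by a path outside $B(z,c')$. By Lemma 2(2), $g$ maps $Z\setminus B(x,r)$ outside $B(gx,c(1,1))$. By Lemma 2(1), $g(B(x,t'r))\subset B(gx,c')$ for a fixed $t'>0$. Pulling back paths gives (L2).

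Theorem A now applies, and condition 2 excludes its exceptional case. ∎

**Proof of Corollary D.** A non-elementary hyperbolic group acts on its boundary, with a visual metric, by uniformly quasi-Möbius maps. The action is cocompact on distinct triples and has no global fixed point (see [BK3]). By Corollary C, the boundary is a quasisphere. As explained in [BK1, §§1 and 11], Sullivan's theorem [S] then conjugates the action to a Möbius action, which extends to a proper cocompact isometric action on $\mathbb H^3$. ∎
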